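\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\dd}{\mathbf d}
\newcommand{\br}[1]{[\![#1]\!]}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

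\begin{document}
\title[Sharp regularity for 3D Klein--Gordon systems]{The sharp regularity threshold for global existence for 3D quasilinear Klein--Gordon systems with unweighted initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much Sobolev regularity small data need in order to generate global solutions of quadratic quasilinear Klein--Gordon systems in three space dimensions, when neither decay nor angular regularity is assumed. For systems with a scalar principal part, small data in $H^s\times H^{s-1}$ give global scattering solutions if $s>\frac72$. Conversely, one fixed polynomial system has, for every $s<\frac72$, arbitrarily small Schwartz data whose solution blows up. The threshold thus lies a full derivative above that of the classical local theory. Global existence rests on a unitary conjugation which removes the linear part of the metric. Blow-up is caused by a small low-frequency wave which acts as a long train of lenses and keeps a high-frequency pulse from dispersing.
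\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}
\subsection{Background and motivation}

We work on $[0,\infty)\times\R^3$ and write $x=(x_1,x')$, $\partial=(\partial_t,\nabla)$, $\Box=\partial_t^2-\Delta$ and $\Lambda=(1-\Delta)^{1/2}$. Repeated Greek indices are summed from $0$ to $3$, and repeated Roman indices from $1$ to $3$. We put $u[t]=(u,\partial_tu)(t)$ and $\cH^s=H^s\times H^{s-1}$.

The object of this paper is the Cauchy problem for the system
\begin{equation}\label{KG}
\Box u+u=h^{\alpha\beta}(u)\partial_\alpha\partial_\beta u+q(u,\partial u),\qquad u[0]\in\cH^s .
\end{equation}
The unknown $u$ is real and vector valued. The $h^{\alpha\beta}=h^{\beta\alpha}$ are smooth real scalar functions with $h^{\alpha\beta}(0)=0$. The term $q$ is a polynomial of degree at most two in $\partial u$, has smooth coefficients, and vanishes to second order at the origin. No null condition is imposed.

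This class covers the general quasilinear equation
\begin{equation}\label{KG2}
\Box u+u=F(u,\partial u,\partial^2u),\qquad u[0]\in H^{s+1}\times H^s,
\end{equation}
where $F$ is smooth, at least quadratic, and affine in $\partial^2u$. Indeed, if $u$ solves \eqref{KG2}, then $(u,\partial u)$ solves a system \eqref{KG} with the same index $s$. For small solutions, division by $1-h^{00}(u)$ brings \eqref{KG} to the form
\begin{equation}\label{KG3}
L_uu=q(u,\partial u),\qquad L_u=\partial_t^2+\Lambda^2-2b^j(u)\partial_j\partial_t-c^{jk}(u)\partial_j\partial_k ,
\end{equation}
with $b(0)=c(0)=0$ and a new $q$ of the same type.

The classical local theory \cite{HKM} applies for $s>\frac52$. For the corresponding wave equations Smith and Tataru \cite{ST2} lowered this to $s>2$, which is optimal by Lindblad's examples \cite{L}. Global existence for small, smooth and rapidly decaying data goes back to Klainerman \cite{K} and Shatah \cite{Sh}; see \cite{IP} for systems with several speeds. Recently Xu and Zhou \cite{XZ} reached the classical index. They obtain global solutions of \eqref{KG2} for every $s>\frac52$ when the data are supported in a fixed ball, with a smallness condition depending on its radius. Their proof uses the Lorentz vector fields, and hence the localization.

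Much less is known in the translation-invariant setting of the local theory, where the data are only small in a Sobolev space. Delort and Fang \cite{DF} proved almost global existence for semilinear equations with a null condition. Schottdorf \cite{Sc} proved global existence for quadratic nonlinearities without derivatives. For \eqref{KG2}, Hou and Yin \cite{HY} obtained global solutions when $s\ge13$. In their study of the one-dimensional problem, Huang, Ifrim and Tataru \cite{HIT} point to near resonances at high frequency as an obstacle to lowering the regularity in cubic energy estimates.

This leaves two questions. Does smallness in $\cH^s$ at the classical index suffice for global existence? If not, what is the right index?

\subsection{Main results}
For the class \eqref{KG} the first answer is no, and the second is $\frac72$.

\begin{theorem}\label{thmG}
Let $s>\frac72$. If $\ep_0=\|u[0]\|_{\cH^s}$ is sufficiently small, then \eqref{KG} has a unique global solution with $u[\cdot]\in C([0,\infty);\cH^s)$, and
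\[
\sup_{t\ge0}\|u[t]\|_{\cH^s}+\|(u,\partial u)\|_{L^2_tL^\infty_x}\le C\ep_0 .
\]
Moreover, there is a solution $u^\infty$ of $\Box u^\infty+u^\infty=0$ with data in $\cH^s$ such that $\|u[t]-u^\infty[t]\|_{\cH^{s'}}\to0$ as $t\to\infty$, for every $s'<s$.
\end{theorem}

Applying this to $(u,\partial u)$ and using the local theory for \eqref{KG2} gives the following.

\begin{corollary}\label{cor}
If $s>\frac72$, then all sufficiently small data in $H^{s+1}\times H^s$ generate global solutions of \eqref{KG2}, which stay small in that space.
\end{corollary}

For the converse, let $w_1,w_2,v,z$ be complex unknowns and $\zeta$ a real one. Put $h=\Re(w_1\overline{w_2})$ and $\mathcal L_h=\Box+1-h\partial_1^2$. The system
\begin{equation}\label{ex}
\mathcal L_hw_1=\mathcal L_hw_2=\mathcal L_hv=0,\qquad \mathcal L_hz=\partial_1v\,\partial_1z,\qquad \mathcal L_h\zeta=\zeta^2+|\partial_1z|^2
\end{equation}
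is of the form \eqref{KG}.

\begin{theorem}\label{thmB}
For every $s<\frac72$ and $\ep>0$ there are Schwartz data for \eqref{ex}, of norm at most $\ep$ in $\cH^s$, whose smooth solution has a finite lifespan $T_*$, with $\limsup_{t\to T_*}\|\zeta(t)\|_{L^\infty}=\infty$.
\end{theorem}

\begin{rem}
Corollary \ref{cor} lowers the index of \cite{HY} from $13$ to $\frac72+$. Compared with \cite{XZ}, it removes all localization at the price of one derivative, and Theorem \ref{thmB} shows that in the class \eqref{KG} this price must be paid. We do not decide the endpoint $s=\frac72$. Our counterexample is a system, and we do not prove that Corollary \ref{cor} is optimal for a single real equation.
\end{rem}

\begin{rem}
The following heuristic explains the index. A pulse of frequency $\mu$, thickness $\mu^{-1}$ and unit width keeps its shape for a time $\mu$. If it has unit norm in $\cH^s$, the quadratic terms act on it during this time with strength $\mu^{5/2-s}$. A wave of frequency one and norm $\mu^{-1/2}$ changes the metric enough to refocus the pulse. By orthogonality, small data can contain almost $\mu$ such lenses, and the total strength becomes almost $\mu^{7/2-s}$.
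\end{rem}

The proof of Theorem \ref{thmG} is a bootstrap argument. Its assumption \eqref{boot1}--\eqref{boot2} says that the solution is bounded in $\cH^s$ and splits into two parts: an approximate free wave, whose source loses one derivative, and a remainder which is integrable in time.
\begin{itemize}
\item \textbf{Step 1.} At each frequency we remove the linear part of the metric by a unitary conjugation (Section \ref{s31}).
\item \textbf{Step 2.} In the new variables a normal form gives the higher-order energy estimate (Section \ref{s32}).
\item \textbf{Step 3.} The same conjugation recovers the splitting with a better constant (Section \ref{s33}).
\end{itemize}
Two estimates make the count of derivatives exact. Lemma \ref{strich} is a Strichartz estimate for local $L^2$ norms, which lets us undo the conjugation in $L^\infty$. Lemma \ref{comm} bounds a commutator by only one derivative of one of its entries.

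For Theorem \ref{thmB}, ordinary lenses are not enough, since the mass makes the pulse spread in its direction of motion. We cancel the mass by means of lenses with a cubic profile (Lemma \ref{optics}).

Several ideas come from earlier work. Normal forms are due to Shatah \cite{Sh}, and their use in the energy is as in \cite{HITW,HY}. Strichartz estimates by subdivision of time appear in \cite{BC,T}. Conjugation by unitary flows is standard for time-dependent Schr\"odinger operators; see \cite{BGMR}. Lemma \ref{comm} is a phase-space analogue of Peller's theorem \cite{P}, and the underlying Littlewood--Paley theory for operators can be found in \cite{M}. Prescribed rough metrics which guide a wave along a ray were constructed in \cite{SS,ST1}. Quadratic potentials and Lie brackets are used to steer Schr\"odinger equations in \cite{BP}. The identity \eqref{groe} is Groenewold's \cite{G}.

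Section \ref{s2} contains the linear and bilinear estimates. Theorems \ref{thmG} and \ref{thmB} are proved in Sections \ref{s3} and \ref{s4}. Appendix \ref{app} collects auxiliary facts.

\section{\textbf{Preliminaries}}\label{s2}

We write $\|\cdot\|$ for the norm of $L^2(\R^3)$ and for the operator norm on it. We put $f^+=f$, $f^-=\bar f$ and $X^\sa=\frac12(X+X^*)$. In Sections \ref{s2} and \ref{s3} the numbers $\lambda,\mu,\nu\ge1$ are dyadic. The Littlewood--Paley projection $P_\lambda$ is supported in $\lambda/2\le\jb\xi\le3\lambda$, and $f_\lambda=P_\lambda f$. Let $\Omega_\lambda=\{\lambda/8\le\jb\xi\le8\lambda\}$. A \emph{dyadic multiplier} is a Fourier multiplier supported in $\jb\xi\sim\lambda$ whose symbol has derivatives of order $j$ bounded by $C_j\lambda^{-j}$.

Define
\[
\|f\|_{[r]}=\sup_x\|f\|_{L^2(B(x,r))},\qquad \|f\|_\ul=\|f\|_{[1]},\qquad \|f\|_\cK=\sum_{j\ge0}2^j\|f\|_{[2^{-j}]} .
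\]
For every $x_0$ we have
\begin{equation}\label{K1}
\|f\|_\ul+\big\||x-x_0|^{-1}\jb{x-x_0}^{-1}f\big\|\ls\|f\|_\cK .
\end{equation}
If $f$ has spectrum in $\Omega_\lambda$, then
\begin{equation}\label{K2}
\|f\|_\infty\ls\lambda^{3/2}\|f\|_{[1/\lambda]}\le\min\big\{\lambda^{3/2}\|f\|_\ul,\ \lambda^{1/2}\|f\|_\cK\big\}.
\end{equation}

\begin{lemma}\label{strich}
Let $\delta>0$ and $n\ge1$. Suppose that $V$ has spatial spectrum in $\Omega_\lambda$ and satisfies $\|V\|_{L^\infty L^2}\le M$ and $\|(\partial_t\pm i\Lambda)V\|_{L^1L^2}\le nM$ on $[0,T]$. Then, uniformly in $T$,
\[
\|V\|_{L^2\cK}\ls\lambda^{1/2+\delta}n^{1/2}M .
\]
\end{lemma}
\begin{proof}
Cut $[0,T]$ into $O(n)$ intervals on which the source has norm at most $M$. By Duhamel's formula it suffices to treat free waves. For $r<1/\lambda$, \eqref{K2} gives $\|f\|_{[r]}\ls(r\lambda)^{3/2}\|f\|_{[1/\lambda]}$. So it suffices to prove, for a real dyadic multiplier $P$ and $1/\lambda\le r\le1$, that
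\begin{equation}\label{loc}
\big\|\,\|e^{it\Lambda}Pf\|_{[r]}\big\|_{L^2_t}\ls r(\lambda\log2\lambda)^{1/2}\|f\| .
\end{equation}
For any two balls $B,B'$ of radius $r$,
\[
\|1_Be^{it\Lambda}P^21_{B'}\|\ls\min\big\{1,\ r^2\lambda|t|^{-1},\ r^3\lambda^{5/2}|t|^{-3/2}\big\}.
\]
The third bound follows from the dispersive estimate $\|e^{it\Lambda}P^2\|_{L^1\to L^\infty}\ls\lambda^{5/2}|t|^{-3/2}$; see \cite[Lemma 2.1]{HY}. The second is needed only for large $\lambda$. Split $P^2$ into three pieces, on each of which one coordinate, say $\xi_1$, has size $\lambda$. For fixed $\xi_1$ the Hessian of $\jb\xi$ in $\xi'$ has two eigenvalues of size $\lambda^{-1}$, so the kernel in $x'$ is $O(\lambda/|t|)$ by stationary phase. Plancherel's theorem in $x_1$ gives the same bound from $L^1_{x'}L^2_{x_1}$ to $L^\infty_{x'}L^2_{x_1}$, and H\"older's inequality in $x'$ gives the second bound.

The minimum above has integral $O(r^2\lambda\log2\lambda)$ in $t$. The $TT^*$ argument, applied to $1_{B(x(t),r)}e^{it\Lambda}P$ for an arbitrary measurable $x(t)$, proves \eqref{loc}.
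\end{proof}

Next we set up a calculus of operators. Fix $\lambda$. For bounded operators on $L^2$ put
\[
\dd X=\big(i[D,X],\,-i\lambda[x,X]\big),\qquad \{X,Y\}=i\lambda[X,Y],\qquad \|X\|_{\nu,k}=\sum_{j\le k}\nu^{-j}\|\dd^jX\| ,
\]
where $D=-i\nabla$ and norms are summed over components. The six derivations $\dd_j$ generate an isometric action $\tau_z$ of $\R^6$, given by conjugation with translations and modulations. On $f(x,D/\lambda)$ it acts by translation of $f$. Define the seminorm
\[
\br X=\sup\big\{\|\{X,Y\}\|:\ Y\text{ bounded},\ \|\dd Y\|\le1\big\}.
\]

\begin{lemma}\label{comm}
For all $\nu$ and $\lambda$ we have $\br X\ls\nu\|X\|_{\nu,2}$.
\end{lemma}
\begin{proof}
The Weyl operators $e_\alpha=\exp i(\alpha'\cdot x+\alpha''\cdot D/\lambda)$, $\alpha\in\R^6$, satisfy
\[
\tau_ze_\alpha=e^{i\alpha\cdot z}e_\alpha,\qquad e_\beta e_\alpha=e^{i\omega(\alpha,\beta)/\lambda}e_\alpha e_\beta,
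\]
where $\omega$ is a symplectic form. Take $\varphi\in C_c^\infty(\R^6)$ equal to $1$ near $0$. For $r>0$ let $\varphi_r$ be the average of the $\tau_z$ against the integrable kernel for which $\varphi_re_\alpha=\varphi(\alpha/r)e_\alpha$. We can write
\[
i\big(1-e^{i\omega(\alpha,\beta)}\big)\varphi(\alpha)\varphi(\beta)=\sum_{j=1}^6i\beta_jk_j(\alpha,\beta),\qquad k_j\in C_c^\infty(\R^{12}).
\]
Let $\kappa_j(z,z')$ be defined by $\iint\kappa_je^{i\alpha\cdot z+i\beta\cdot z'}dz\,dz'=k_j(\alpha/\mu,\mu\beta/\lambda)$. Its $L^1$ norm is independent of $\mu$ and $\lambda$. We claim that
\[
\{\varphi_\mu X,\varphi_{\lambda/\mu}Y\}=\mu\sum_j\iint\kappa_j(z,z')\,\tau_zX\ \tau_{z'}\dd_jY\,dz\,dz' .
\]
This holds for $X=e_\alpha$ and $Y=e_\beta$. Once $\dd_j$ is moved onto the kernel, both sides are separately weak-$*$ continuous in $X$ and $Y$. The Weyl operators span a weak-$*$ dense subspace, so the claim follows.

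Since $\|Y-\varphi_{\lambda/\mu}Y\|\ls\mu\lambda^{-1}\|\dd Y\|$, we obtain $\br{\varphi_\mu X}\ls\mu\|X\|$. Now write $X=\varphi_\nu X+\sum_{\mu>\nu}X_\mu$ with $X_\mu=(\varphi_\mu-\varphi_{\mu/2})X$. We have $X_\mu=\varphi_{C\mu}X_\mu$ and $\|X_\mu\|\ls\mu^{-2}\|\dd^2X\|$. Summation over $\mu$ finishes the proof.
\end{proof}

For $\nu\ls\lambda$, we write $m\in S(\nu,\lambda)$ if $m(\eta,\xi)$ is supported in $\jb\eta\sim\nu$, $\jb\xi\sim\lambda$ and $|\partial_\eta^\alpha\partial_\xi^\beta m|\ls\nu^{-|\alpha|}\lambda^{-|\beta|}$. For signs $\iota,\kappa$ set
\[
T_m(f)g=(2\pi)^{-6}\iint e^{ix\cdot(\eta+\xi)}m(\eta,\xi)\hat f(\eta)\hat g(\xi)\,d\eta\,d\xi,\qquad
\Phi_{\iota\kappa}=\jb{\xi+\eta}-\iota\jb\eta-\kappa\jb\xi .
\]
If $(\partial_t+i\Lambda)f=f_1$ and $(\partial_t+i\Lambda)g=g_1$, then
\begin{equation}\label{nf}
(\partial_t+i\Lambda)T_m(f^\iota)g^\kappa=T_{i\Phi_{\iota\kappa}m}(f^\iota)g^\kappa+T_m(f_1^\iota)g^\kappa+T_m(f^\iota)g_1^\kappa .
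\end{equation}
In terms of the derivation $\cD X=\partial_tX+i[\Lambda,X]$, the case $\kappa=+$ reads
\begin{equation}\label{nf2}
\cD T_m(f^\iota)=T_{i\Phi_{\iota+}m}(f^\iota)+T_m(f_1^\iota).
\end{equation}

\begin{lemma}\label{bil}
For $m\in S(\nu,\lambda)$ and every $k$,
\[
\|T_m(f)\|_{\nu,k}\ls\|f\|_\infty,\quad
\|T_{m/\Phi_{\iota+}}(f)\|_{\nu,k}\ls\nu^{3/2}\|f\|_\ul,\quad
\|T_{m/\Phi_{\iota-}}(f)\|_{\nu,k}\ls\frac{\nu^{5/2}}\lambda\|f\|_\ul .
\]
The last two bounds also hold for the operator norms on $L^2_\ul$.
\end{lemma}
\begin{proof}
The derivations $\dd$ replace a symbol $m$ by $i\eta m$ or $\lambda\partial_\xi m$. The first bound follows because symbols in $S(\nu,\lambda)$ have uniformly integrable kernels.

The product of the four phases $\Phi_{\pm\pm}$ equals $-\Theta$, where
\[
\Theta=3+4\big(|\xi|^2+|\eta|^2+\xi\cdot\eta+|\xi\wedge\eta|^2\big)\sim\lambda^2+|\xi\wedge\eta|^2 .
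\]
On the support of $m$, differentiation gives
\[
|\partial_\eta^\alpha\partial_\xi^\beta\Theta|\ls(\nu/\lambda)^{|\beta|}\Theta,\qquad
|\partial_\eta^\alpha\partial_\xi^\beta\Phi_{\iota+}|\ls(\nu/\lambda)^{|\beta|}\nu,\qquad
|\partial_\eta^\alpha\partial_\xi^\beta\Phi_{\iota-}|\ls(\nu/\lambda)^{|\beta|}\lambda .
\]
For the first of these, use $\lambda+|\xi\wedge\eta|\ls\Theta^{1/2}$. Writing $-1/\Phi$ as the product of the other three phases divided by $\Theta$, we get
\[
\Big|\partial_\eta^\alpha\partial_\xi^\beta\frac m{\Phi_{\iota+}}\Big|\ls\Big(\frac\nu\lambda\Big)^{|\beta|}\frac{\nu\lambda^2}\Theta,\qquad
\Big|\partial_\eta^\alpha\partial_\xi^\beta\frac m{\Phi_{\iota-}}\Big|\ls\Big(\frac\nu\lambda\Big)^{|\beta|}\frac{\nu^2\lambda}\Theta .
\]
Let $\eta_\perp$ be the component of $\eta$ orthogonal to $\xi$. Then $\lambda^2/\Theta\ls\jb{\eta_\perp}^{-2}$, and this function has norm $O(\nu^{1/2})$ in $L^2(|\eta|\ls\nu)$. Lemma \ref{ulem} gives the result.
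\end{proof}

\section{\textbf{Proof of Theorem \ref{thmG}}}\label{s3}

Fix $0<\delta<s-\frac72$. For a solution of \eqref{KG3} put $U=u+i\Lambda^{-1}\partial_tu$. Then $u=\Re U$, $\partial_tu=\Lambda\Im U$, and
\begin{equation}\label{U}
(\partial_t+i\Lambda)U=\cN:=i\Lambda^{-1}\big(2b^j\partial_j\partial_tu+c^{jk}\partial_j\partial_ku+q\big).
\end{equation}
We make the following bootstrap assumption on $[0,T]$. First,
\begin{equation}\label{boot1}
\|U\|_{L^\infty H^s}\le\ep .
\end{equation}
Second, for each $\lambda$ there is a splitting $U_\lambda=V^\lambda+R^\lambda$ into functions with spectrum in $\Omega_\lambda$ such that, with $f^\lambda=(\partial_t+i\Lambda)V^\lambda$,
\begin{equation}\label{boot2}
\|V^\lambda\|_{L^\infty L^2}+\lambda^{-1}\|f^\lambda\|_{L^1L^2}+\lambda^{-1}\|R^\lambda\|_{L^2L^2}+\lambda^{-5/2-\delta}\|R^\lambda\|_{L^1L^\infty}\le\ep\lambda^{-s}.
\end{equation}

\begin{proposition}\label{improve}
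If \eqref{boot1}--\eqref{boot2} hold and $\ep$ is small, then they hold, for a new splitting, with $\ep$ replaced by $C_0(\ep_0+\ep^{3/2})$. The constant $C_0$ and the smallness condition do not depend on $T$.
\end{proposition}

We first record what the assumption gives. By Lemma \ref{strich} with $n=\nu$,
\begin{equation}\label{VK}
\|V^\nu\|_{L^2\cK}+\|U_\nu\|_{L^2L^2_\ul}\ls\ep\nu^{1+\delta-s}.
\end{equation}
Define the functions of time $a_\nu=\nu^{5/2}\|V^\nu\|_\ul$ and
\[
a=\sum_\nu\big(a_\nu+\nu^2\|V^\nu\|_\infty+\nu\|U_\nu\|_\infty\big),\qquad
\beta=a^2+\sum_\nu\big(\nu^{5/2}\|f^\nu\|+\nu\|R^\nu\|_\infty\big).
\]
Then
\begin{equation}\label{ab}
\|a\|_{L^2}+\|a\|_{L^\infty}+\|\beta\|_{L^1}+\sup_t\sum_\nu\nu a_\nu\ls\ep .
\end{equation}
Indeed, by \eqref{K2}, \eqref{boot2} and \eqref{VK}, each dyadic term is $O(\ep\nu^{7/2+\delta-s})$ in the stated norm. For $\|R^\nu\|_{L^2L^\infty}$ we interpolate between \eqref{boot2} and $\|R^\nu\|_{L^\infty L^\infty}\ls\ep\nu^{3/2-s}$.

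Split $\cN=\cN_2+\cN_3$ into its quadratic part and the rest. Writing the second-order terms in \eqref{U} in divergence form and using Lemma \ref{std}, we find
\begin{equation}\label{N}
\|\cN\|_{H^{s-1}}\ls\ep a,\qquad \|\cN_3\|_{H^{s-1}}\ls\ep a^2,\qquad \|\cN_\nu\|_\infty\ls a^2 ,
\end{equation}
where in the last bound $\cN_\nu$ stands for the dyadic piece $P_\nu\cN$. The characteristic roots of $L_u$ are
\begin{equation}\label{roots}
p_\pm(u,\xi)=-b^j\xi_j\pm\big(\jb\xi^2+c^{jk}\xi_j\xi_k+(b^j\xi_j)^2\big)^{1/2}.
\end{equation}

\subsection{The unitary conjugation}\label{s31}
Fix $\lambda$. Let $\chi$ be the symbol of a real dyadic multiplier which equals $1$ on a sufficiently wide region $\jb\xi\sim\lambda$. Put
\[
e(\xi)=\lambda^{-1}\chi(\xi)\,\partial_up_+(0,\xi),\qquad H_\nu=\big(\Re V^\nu\cdot e(D)\big)^\sa,\qquad H=\sum_{\nu\le2^{-10}\lambda}H_\nu .
\]
These operators are scalar: they act in the same way on every component of $U$.

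\begin{proposition}\label{conj}
There are unitary operators $W(t)$ and self-adjoint operators $H^\sharp(t)$ such that
\begin{gather}
W(\partial_t+i\Lambda+i\lambda H)W^*=\partial_t+i\Lambda+i\lambda H^\sharp,\qquad \|H^\sharp\|+\br{H^\sharp}\ls\beta,\label{W1}\\
\|W-1\|\ls\lambda a,\qquad \|[x_j,W]\|+\|[x_j,[x_k,W]]\|\ls a,\label{W2}\\
\|W^*YW-Y\|\ls a\|\dd Y\|,\qquad \br{WXW^*}\ls\br X\quad\text{for all }X,Y.\label{W3}
\end{gather}
\end{proposition}
\begin{proof}
By \eqref{nf2} and Lemma \ref{bil}, there are self-adjoint operators $S_\nu$ and $H_\nu'$ with $\cD S_\nu=H_\nu+H_\nu'$ and
\begin{equation}\label{S}
\|H_\nu\|_{\nu,k}\ls\|V^\nu\|_\infty,\qquad \|S_\nu\|_{\nu,k}\ls\nu^{-1}a_\nu,\qquad \|H_\nu'\|_{\nu,k}\ls\nu^{3/2}\|f^\nu\| .
\end{equation}
Lemma \ref{comm} gives $\br{S_\nu}\ls a_\nu$ and $\br{\dd S_\nu}\ls\nu a_\nu$. Let $G_\nu^\theta=e^{i\theta\lambda S_\nu}$, $G_\nu=G_\nu^1$, and
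\[
W=\cdots G_4G_2G_1\qquad(\nu\le2^{-10}\lambda).
\]
The order of the factors matters. Denote partial products by $W_{\le\nu}$ and $W_{>\nu}$, so that $W=W_{>\nu}W_{\le\nu}$.

By \eqref{S}, $\lambda S_\nu$ has norm $O(\lambda a_\nu)$, and its first and second commutators with $x$ have norm $O(a_\nu)$. This gives \eqref{W2}. The first bound in \eqref{W3} follows from $\|G_\nu^*YG_\nu-Y\|\le\|\{S_\nu,Y\}\|$.

For $Y_\theta=G_\nu^{-\theta}YG_\nu^\theta$ we have
\[
\partial_\theta\dd Y_\theta=-\{S_\nu,\dd Y_\theta\}-\{\dd S_\nu,Y_\theta\}.
\]
The first term generates isometries, and the second is $O(\nu a_\nu\|\dd Y_\theta\|)$. Hence $\|\dd Y_\theta\|\le e^{C\nu a_\nu}\|\dd Y\|$ for $|\theta|\le1$. Let $G$ be any product of factors $G_\nu^\theta$, $|\theta|\le1$, with distinct $\nu$. By \eqref{ab}, $\|\dd(G^*YG)\|\ls\|\dd Y\|$. Since $\{GXG^*,Y\}=G\{X,G^*YG\}G^*$, it follows that
\begin{equation}\label{eg}
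\br{GXG^*}\ls\br X .
\end{equation}
This proves the rest of \eqref{W3}.

The identity $G_\nu\cD G_\nu^*=-i\lambda\int_0^1G_\nu^\theta(\cD S_\nu)G_\nu^{-\theta}d\theta$ shows that the conjugation formula in \eqref{W1} holds with
\[
H^\sharp=\sum_\nu W_{>\nu}\Big(W_{\le\nu}H_\nu W_{\le\nu}^*-\int_0^1G_\nu^\theta(H_\nu+H_\nu')G_\nu^{-\theta}d\theta\Big)W_{>\nu}^* .
\]
Subtract $H_\nu$ from both terms in the parentheses and telescope. Then $H^\sharp$ becomes a sum of integrals, over bounded ranges of $\theta$, of conjugates $GXG^*$. Here $X$ is either $H'_\nu$ or $\{S_{\nu'},H_\nu\}$ with $\nu'\le\nu$. Because $\nu'\le\nu$, the Leibniz rule, Lemma \ref{comm} and \eqref{S} give
\[
\|\{S_{\nu'},H_\nu\}\|_{\nu,2}\ls a_{\nu'}\,\nu\|V^\nu\|_\infty .
\]
One more application of Lemma \ref{comm}, together with \eqref{eg}, yields
\[
\|H^\sharp\|+\br{H^\sharp}\ls\sum_{\nu'\le\nu}a_{\nu'}\nu^2\|V^\nu\|_\infty+\sum_\nu\nu^{5/2}\|f^\nu\|\ls\beta .\qedhere
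\]
\end{proof}

\subsection{Higher-order energy estimates}\label{s32}
We prove that
\begin{equation}\label{high}
\|U\|_{L^\infty H^s}\ls\ep_0+\ep^{3/2}.
\end{equation}
Below, $c_\lambda=c_\lambda(t)$ denotes a sequence, which may change from line to line, with $\sup_t\|c(t)\|_{\ell^2}\ls\ep$.

\subsubsection{\textbf{The diagonal equation}}
Let $P$ be a dyadic multiplier supported where $\chi=1$. We claim that there are a function $Z$ and a scalar self-adjoint operator $H^\flat$ with
\begin{equation}\label{Z}
\|Z-PU\|+\big\|\big(\partial_t+i\Lambda+i\lambda(H+H^\flat)\big)Z\big\|\ls a\lambda^{-s}c_\lambda,\qquad \br{H^\flat}\ls\beta .
\end{equation}
Put $v=\Lambda^{-1}Pu$. By Lemma \ref{std}, $\|L_uv\|\ls a\lambda^{-s}c_\lambda$. Let $A_\pm$ be the operator with symbol $\chi(\xi)(p_\pm(u(t,x),\xi)\mp\jb\xi)$. Expanding in a Fourier series in $\xi/\lambda$ writes $\lambda^{-1}A_\pm$ as a rapidly convergent sum of terms $g(u)P'$, where $g(0)=0$ and $P'$ is a dyadic multiplier. The commutators of $g(u)$ with $\Lambda$ and with $\lambda P'$ have norm $O(a)$, and $\|\partial_tA_-\|\ls\lambda a$. By \eqref{roots} we therefore have
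\[
(\partial_t+i\Lambda+iA_+)(\partial_t-i\Lambda+iA_-)v=L_uv+O_{L^2}(a\lambda\|v\|),\qquad \|A_+-A_+^\sa\|\ls a .
\]
Take $Z=i(\partial_t-i\Lambda+iA_-)v=PU-A_-v$.

It remains to expand $A_+^\sa$. In the part linear in $u$, the frequencies $\nu>2^{-10}\lambda$ contribute an operator of norm $O(a)$. The parts $V^\nu$ of the other frequencies give $\lambda H$. Let $\lambda H^\flat$ consist of their parts $R^\nu$ and of the Taylor remainder. Lemma \ref{comm} gives $\br{gP'}\ls\sum_\nu\nu\|g_\nu\|_\infty$ for any function $g$. So Lemma \ref{std} yields $\br{H^\flat}\ls\sum_\nu\nu\|R^\nu\|_\infty+a^2$, and \eqref{Z} follows.

\subsubsection{\textbf{Reduction to cubic terms}}
Set
\[
\mathcal E=\sum_\lambda\lambda^{2s-2}E_\lambda\sim\|U\|_{H^s}^2,\qquad E_\lambda=\int|\partial_tu_\lambda|^2+|\Lambda u_\lambda|^2+c^{jk}\partial_ju_\lambda\cdot\partial_ku_\lambda\,dx .
\]
Then
\begin{gather*}
\frac{dE_\lambda}{dt}=\int2L_uu_\lambda\cdot\partial_tu_\lambda+\partial_tc^{jk}\,\partial_ju_\lambda\cdot\partial_ku_\lambda-2\partial_jc^{jk}\,\partial_ku_\lambda\cdot\partial_tu_\lambda-2\partial_jb^j|\partial_tu_\lambda|^2\,dx,\\
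L_uu_\lambda=P_\lambda q+2[P_\lambda,b^j]\partial_j\partial_tu+[P_\lambda,c^{jk}]\partial_j\partial_ku .
\end{gather*}
By Lemma \ref{std}, the terms of degree at least four in $d\mathcal E/dt$ are $O(\ep^2a^2)$.

In the cubic terms, express $u$ and $\partial_tu$ through $U^\pm$ and decompose dyadically. We obtain a sum over $\nu\ls\lambda\sim\lambda'$ of boundedly many terms
\begin{equation}\label{I}
\nu\lambda^{2s}\int\big(T_m(U_\nu^\iota)U_\lambda^\kappa\big)\,U_{\lambda'}^{\kappa'}\,dx,\qquad m\in S(\nu,\lambda),
\end{equation}
where each $U$ stands for one component. Let us check the size for the commutator terms. Their symbol has size $\nu\lambda^{2s}$, $\nu^2\lambda^{2s-1}$ or $\nu^{2s-1}\lambda^2$, according as the lowest frequency falls on the coefficient, on the factor with two derivatives, or on the last factor. The other terms obey the same bounds.

There are two cases, up to complex conjugation.
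\begin{itemize}
\item \textbf{Case 1}: $\kappa=\kappa'=-$, and either $\nu\ll\lambda$ or $\iota=-$.
\item \textbf{Case 2}: $\kappa=+$ and $\kappa'=-$.
\end{itemize}
Indeed, if $\kappa=\kappa'=-\iota$ and all three frequencies are comparable, then exchanging $U_\nu^\iota$ and $U_{\lambda'}^{\kappa'}$ leads to Case 2.

\subsubsection{\textbf{Case 1}}
Here $|\Phi_{\iota-}|\sim\lambda$ and $\lambda m/\Phi_{\iota-}\in S(\nu,\lambda)$. By \eqref{nf} and \eqref{N}, the term \eqref{I} is the time derivative of a quantity of size $\nu\lambda^{-1}ac_\lambda^2$, up to an error
\[
O\big(\nu\lambda^{-1}a^2c_\lambda^2+\nu\|U_\nu\|_\infty ac_\lambda^2\big).
\]
Summing in $\nu$ and $\lambda$ and integrating in time gives $O(\ep^3)$.

\subsubsection{\textbf{Case 2}}
We sum over $\nu$ first. Replacing $U_\nu$ by $V^\nu$ costs $O(\beta c_\lambda^2)$. Absorbing the projections into $m$, we are left with $\lambda^{2s}\jb{OPU,PU}$. Here $P$ is a dyadic multiplier and $O$ is a matrix whose entries have the form $\sum_\nu\nu T_m((V^\nu)^\iota)$. By \eqref{nf2}, Lemma \ref{bil} and \eqref{ab}, there is an operator $B$ with
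\[
\|O\|+\|\dd O\|+\|B\|\ls a,\qquad \|\dd B\|\ls\ep,\qquad \|\cD B-O\|\ls\beta .
\]
Let $Z$ be as in \eqref{Z} and put $\tilde Z=WZ$. By Proposition \ref{conj},
\[
\|(\partial_t+i\Lambda+i\lambda\tilde H)\tilde Z\|\ls a\lambda^{-s}c_\lambda,\qquad \tilde H=H^\sharp+WH^\flat W^*,\qquad \br{\tilde H}\ls\beta .
\]
Since $\tilde H$ is scalar and self-adjoint,
\[
\frac d{dt}\jb{B\tilde Z,\tilde Z}=\big\langle(\cD B+\{\tilde H,B\})\tilde Z,\tilde Z\big\rangle+O(a^2\lambda^{-2s}c_\lambda^2)=\jb{O\tilde Z,\tilde Z}+O(\beta\lambda^{-2s}c_\lambda^2).
\]
By \eqref{W3}, $\|W^*OW-O\|\ls a^2$. Together with \eqref{Z} this gives
\[
\lambda^{2s}\jb{OPU,PU}=\frac d{dt}\lambda^{2s}\jb{B\tilde Z,\tilde Z}+O(\beta c_\lambda^2),\qquad \lambda^{2s}|\jb{B\tilde Z,\tilde Z}|\ls\ep c_\lambda^2 .
\]
Summing in $\lambda$ and integrating in time again gives $O(\ep^3)$. This proves \eqref{high}.

\subsection{Lower-order estimates}\label{s33}
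We now construct the new splitting. Fix $\lambda$. We write $\cR$ for any function with $\|\cR\|_{L^1L^2}\ls\ep^2\lambda^{1-s}$. By \eqref{N}, the contribution of $\cN_3$ to the equation for $U_\lambda$ is of this type.

Decompose $P_\lambda\cN_2$ according to the frequencies $\nu\le\lambda'$ of its two factors. The symbols have size $\lambda'^2/\lambda$, and $\lambda'\gtrsim\lambda$. Replacing $U_\nu$ by $V^\nu$ produces a term $\cR$, since $\sum_\nu\|R^\nu\|_{L^1L^\infty}\ls\ep$.

If $\nu>2^{-10}\lambda$, then $\nu\sim\lambda'$. If $\nu\le2^{-10}\lambda$, then $\lambda'\sim\lambda$. In this second case, the part of $\cN$ which is of first order and acts on $U$ rather than $\bar U$ has symbol $i(b^j\xi_j-c^{jk}\xi_j\xi_k/2\jb\xi)$. To first order in $u$ this is $-i(p_+-\jb\xi)$. So these terms add up to $-i\lambda H_\nu U_\lambda$, up to symbols of size $\nu$. Consequently,
\begin{equation}\label{Ul}
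(\partial_t+i\Lambda+i\lambda H)U_\lambda=\sum_{\lambda'\gtrsim\lambda}\sum_{\nu\ls\lambda'}\frac{\lambda'}\lambda\,\Pi\Big(\nu T_m\big((V^\nu)^\iota\big)U_{\lambda'}+\lambda'T_{m'}\big((V^\nu)^\iota\big)\bar U_{\lambda'}\Big)+\cR .
\end{equation}
Here $m,m'\in S(\nu,\lambda')$, the dyadic multipliers $\Pi$ are supported in $\lambda/4\le\jb\xi\le4\lambda$, and bounded sums over signs and components are understood.

Let $\cB$ be the sum in \eqref{Ul} with $m$ and $m'$ divided by $i\Phi_{\iota+}$ and $i\Phi_{\iota-}$. By Lemma \ref{bil}, each operator acting on $U_{\lambda'}^\pm$ in $\cB$ has norm $O(a_\nu\lambda'/\lambda)$, both on $L^2$ and on $L^2_\ul$. Using \eqref{K2} and \eqref{VK}, we get
\begin{equation}\label{B}
\|\cB\|\ls\ep a\lambda^{-s},\qquad
\|\cB\|_{L^1L^\infty}\ls\lambda^{3/2}\|a\|_{L^2}\sum_{\lambda'\gtrsim\lambda}\frac{\lambda'}\lambda\|U_{\lambda'}\|_{L^2L^2_\ul}\ls\ep^2\lambda^{5/2+\delta-s}.
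\end{equation}
Apply \eqref{nf} to $\cB$. The terms containing $f^\nu$ have $L^2$ norm $O(\ep\beta\lambda^{-s})$. The terms containing $P_{\lambda'}\cN$, and also $\lambda H\cB$, have $L^2$ norm $O(\ep a^2\lambda^{1-s})$. So $Z=U_\lambda-\cB$ satisfies $(\partial_t+i\Lambda+i\lambda H)Z=\cR$, and \eqref{W1} gives
\[
(\partial_t+i\Lambda)WZ=\cR .
\]

Let $P$ be a real dyadic multiplier supported in $\Omega_\lambda$ and equal to $1$ for $\lambda/4\le\jb\xi\le4\lambda$, so that $PZ=Z$. The new splitting is
\[
\tilde V=PWZ,\qquad \tilde R=U_\lambda-\tilde V=\cB+P(W^*-1)WZ .
\]
By \eqref{high}, \eqref{W2} and \eqref{B},
\[
\|\tilde V\|_{L^\infty L^2}\ls(\ep_0+\ep^{3/2})\lambda^{-s},\qquad
\|(\partial_t+i\Lambda)\tilde V\|_{L^1L^2}+\|\tilde R\|_{L^2L^2}\ls\ep^2\lambda^{1-s}.
\]
Lemma \ref{strich} then gives $\|\tilde V\|_{L^2\cK}\ls\ep\lambda^{1+\delta-s}$.

It remains to bound $P(W^*-1)WZ$ in $L^1L^\infty$. Write $WZ=\tilde V+[W,P]Z$. Since $\|\dd P\|\ls1$, \eqref{W3} gives $\|[W,P]\|\ls a$. By Bernstein's inequality and \eqref{W2},
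\[
\|P(W^*-1)[W,P]Z\|_\infty\ls\ep a^2\lambda^{5/2-s}.
\]
For the other part, let $\phi$ be the kernel of $P$ centered at $x_0$, so that $\||x-x_0|^j\phi\|\ls\lambda^{3/2-j}$. Commuting $x-x_0$ once or twice through $W-1$ and using \eqref{W2}, we get
\[
\big\||x-x_0|\jb{x-x_0}(W-1)\phi\big\|\ls\lambda^{3/2}a .
\]
Hence \eqref{K1} gives
\[
|P(W^*-1)\tilde V(x_0)|=|\jb{\tilde V,(W-1)\phi}|\ls\lambda^{3/2}a\|\tilde V\|_\cK .
\]
Integrating in time, we obtain $\|\tilde R\|_{L^1L^\infty}\ls\ep^2\lambda^{5/2+\delta-s}$. This proves Proposition \ref{improve}.

\subsection{Conclusion of the proof}
Suppose that \eqref{boot1}--\eqref{boot2} hold on $[0,T]$ with a small $\ep$. By the local theory, the solution extends to $[T,T+1]$ with norm $O(\ep)$. Continue $R^\lambda$ there as a free wave and put $V^\lambda=U_\lambda-R^\lambda$. Since $\|R^\lambda(T)\|\ls\ep\lambda^{-s}$, the assumption holds on $[0,T+1]$ with $C_1\ep$ in place of $\ep$, where $C_1$ does not depend on $T$.

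Start at $T=0$ with $R^\lambda=0$, and take $C_0$ large and $\ep_0$ small. By induction and Proposition \ref{improve}, the assumption holds with $\ep=2C_0\ep_0$ for every integer $T$. This gives the global solution, and \eqref{ab} gives its $L^2L^\infty$ bound.

For scattering, fix $\lambda$ and let $T\to\infty$. The remainders have a weak limit point $R\in L^2([0,\infty);L^2)$. By \eqref{boot2} and lower semicontinuity, $e^{it\Lambda}(U_\lambda-R)$ has bounded variation in $L^2$, and so it has a limit as $t\to\infty$. The function $e^{it\Lambda}U_\lambda$ is Lipschitz in $t$ and differs from it by an element of $L^2L^2$. Hence it has the same limit. Together with the $H^s$ bound, this gives convergence of $e^{it\Lambda}U$ in $H^{s'}$ for $s'<s$, to an element of $H^s$. \qed

\section{\textbf{Proof of Theorem \ref{thmB}}}\label{s4}

The letters of Section \ref{s3} are now free for other uses. Since the Sobolev norms increase with $s$, we may assume that $3<s<\frac72$.

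\subsection{A periodic system of lenses}
Consider Schwartz functions of $(Y,X)\in\R\times\R^2$, where $X=(X_2,X_3)$, and let $\xi$ be the variable dual to $Y$. Let $\mathcal S_+$ be the algebra of those whose spectrum in $\xi$ is a compact subset of $(0,\infty)$. Bounds in $\mathcal S_+$ refer to all Schwartz seminorms, with a fixed spectrum. Bounds for operators are understood on such bounded sets.

For $0\le\rho<1$ and real polynomials $Q_j(x')=\alpha_j|x'|^2+\alpha_j'x_2^3$, put
\[
\mathcal G=\frac i{2\xi}(\Delta_X-\rho^2),\qquad E^\sigma=e^{\sigma\mathcal G},\qquad
k_j=i\xi\big(\alpha_j|X|^2+\rho\alpha_j'X_2^3\big),\qquad K_j^\theta=e^{\theta k_j}.
\]
Thus $k_j=\rho^{-2}Q_j(\rho X)\partial_Y$. The operators $E^\sigma$ and $K_j^\theta$ are unitary and preserve $\mathcal S_+$. We omit exponents equal to $1$.

\begin{lemma}\label{optics}
Let $m,k\ge1$. There are an integer $d$, polynomials $Q_1,\dots,Q_d$ as above and $g_0\in\mathcal S_+$, all independent of $\rho$, with the following properties.
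\begin{itemize}
\item[(i)] $E^{1/2}K_dEK_{d-1}\cdots EK_1E^{1/2}=I+O(\rho^k)$.
\item[(ii)] Take $\rho=0$. Let $\cU_0(\sigma)$, $0\le\sigma\le d$, be the evolution which starts from $I$, follows $E^\sigma$, and applies $K_j$ at time $j-\frac12$. Define
\[
\overline\cM g=\frac1d\int_0^d\cU_0^{-1}\big((\cU_0g_0)(\cU_0g)\big)\,d\sigma .
\]
Then $\overline\cM^mg_0\ne0$.
\end{itemize}
\end{lemma}
\begin{proof}
\textbf{Step 1: reversing the free flow.} Let $F^\sigma=e^{i\sigma\Delta_X/2\xi}$ and $L_c=e^{ic\xi|X|^2/2}$. For fixed $\xi>0$ these operators belong to the tensor square of the one-dimensional metaplectic representation \cite[Chapter 4]{F}. The sign ambiguity cancels in the square, so this is a representation of $SL_2(\R)$. In it, $F^\sigma$ corresponds to $\left(\begin{smallmatrix}1&\sigma\\0&1\end{smallmatrix}\right)$ and $L_c$ to $\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$. Multiplying matrices gives, for $n\ge1$,
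\begin{equation}\label{rev}
F^{-n}=L_{c/n}\,F\,L_c\,F\,L_{c/n},\qquad c=-(n+2).
\end{equation}

\textbf{Step 2: cancelling the mass.} Write $x=X_2$ and $p=-i\xi^{-1}\partial_{X_2}$. A direct computation gives
\begin{equation}\label{groe}
[x^3,p^3]-3[xpx,pxp]=-3i\xi^{-3}.
\end{equation}
The operators $x^3,xpx,pxp,p^3$ are real linear combinations of $(x+np)^3$, $0\le n\le3$. Put $Z_n=i\xi(x+np)^3$. By \eqref{groe}, $i/2\xi$ is a real linear combination of the commutators $[Z_n,Z_{n'}]$.

A connected Lie group is generated by the one-parameter subgroups of any family which generates its Lie algebra (the Chow--Rashevskii theorem). Apply this to the free nilpotent group of step $\max(k,2)$ on four generators, and substitute $\kappa Z_n$ for the generators. We obtain a finite product with
\[
\mathcal W_0=\prod_le^{\kappa c_lZ_{n_l}}=e^{i\kappa^2/2\xi}+O(\kappa^k).
\]
The identity holds first for Taylor series in $\kappa$. Each factor $e^{\kappa cZ_n}=F^{-n}e^{i\kappa c\xi x^3}F^n$ depends smoothly on $\kappa$ on $\mathcal S_+$, so the remainder bound follows. By \eqref{rev}, $\mathcal W_0$ is a product of quadratic and cubic phase factors and of a fixed number $d_0$ of factors $F$.

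For an integer $n$ to be chosen, consider $\mathcal W_0F^{-n}F^n$ with $F^{-n}$ written as in \eqref{rev}. Put $d=d_0+n+2$ and $\kappa=\sqrt d\,\rho$. After merging adjacent phase factors, this product has the form $K_dF\cdots K_1F$, with $K_j=I$ for $j<n$. Since $E=e^{-i\rho^2/2\xi}F$, we get $K_dE\cdots K_1E=I+O(\rho^k)$. Conjugation by $E^{1/2}$ gives (i).

\textbf{Step 3: the mean interaction.} Fix $0\ne\varphi\in C_c^\infty((1,2))$ and let $B=n^{3/2}$. Let $g_0$ have Fourier transform $\varphi(\xi)e^{-\xi|X|^2/2B}$ in $Y$. Then $\cU_0(\sigma)g_0$ has Fourier transform
\[
\varphi(\xi)\,r^{-1}\exp\big(i\xi r'|X|^2/2r\big).
\]
Here $r(\sigma)\in\mathbb C$ is continuous and is affine between half-integers, $r(0)=1$, and $\Im(\bar rr')=1/B$. On a segment which avoids the origin, $\arg r$ changes by less than $\pi$. Since $(\arg r)'=B^{-1}|r|^{-2}$, we have $\int|r|^{-2}\le\pi B$ between consecutive half-integers. Also $\|\cU_0g_0\|_\infty\ls|r|^{-1}$. So the interval $[n-\frac12,d]$ contributes to $\overline\cM$ an operator of norm $O(B^{1/2}/n)=O(n^{-1/4})$ on $L^2$.

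Now rescale $X$ by $B^{1/2}$, so that $g_0$ becomes a fixed function $g_*$. The contribution of $[0,n-\frac12]$ becomes $1+o(1)$ times the mean of the operators $g\mapsto F^{-\sigma}((F^\sigma g_*)(F^\sigma g))$ over $0\le\sigma\le(n-\frac12)/B$. As $n\to\infty$, this mean stays bounded and converges strongly to multiplication by $g_*$. Hence the rescaled $\overline\cM^mg_0$ tends to $g_*^{m+1}\ne0$, and (ii) holds for large $n$.
\end{proof}

\subsection{Construction of the metric}
Choose, in this order,
\[
\gamma=\tfrac14\big(\tfrac72-s\big),\qquad m>3/\gamma,\qquad 0<\delta<\gamma/(3m+3),\qquad k\ge1/\delta,
\]
with $m,k$ integers, and apply Lemma \ref{optics}. Implicit constants may depend on these choices. The large parameter is $\ell$. Let $J\sim\ell^{1-\gamma}$ be a multiple of $d$, and set
\[
\rho=\ell^{-\delta},\qquad\mu=\ell\rho^{-2},\qquad T=J\ell,\qquad \ep_w=(J/\ell)^{1/2}\sim\ell^{-\gamma/2}.
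\]
For $1\le j\le J$ let $I_j=[(j-1)\ell,j\ell)$, with midpoint $t_j$. Extend $Q_j$ periodically in $j$, and put $y=x_1-t$. Fix $\psi$ with $\hat\psi\in C_c^\infty((1,2))$ and $\|\psi\|_{L^2(\R)}=1$. Let
\[
\vartheta(t)=\int_{-\ell/2}^t|\psi|^2\Big/\int_{-\ell/2}^{\ell/2}|\psi|^2 .
\]
From now on, space-time norms are taken over $[0,T]\times\R^3$.

\begin{lemma}\label{metric}
There are Schwartz data for $w=(w_1,w_2)$, of size $O(\ep_w)$ in every $\cH^N$, for which the first two equations in \eqref{ex} have a global smooth solution when $\ell$ is large. It satisfies
\begin{equation}\label{h1}
\|h\|_{L^\infty W^{3,\infty}}+\|h\|_{L^1W^{3,\infty}}+\|\partial_th\|_{L^1L^\infty}\ls\ep_w^2 .
\end{equation}
Moreover, $h=-2\ell^{-1}\vartheta'(t-t_j)Q_j(x')+h'+h''$ for $t\in I_j$, where
\begin{equation}\label{h2}
|h'|\ls\frac{|y|+|x'|^{k+3}}{\ell\jb{t-t_j}^2}+\frac{\jb{x'}^3}{\ell^4}+|y|^4,\qquad \|h''\|_{L^1L^\infty}\ls\ep_w^2/\ell .
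\end{equation}
\end{lemma}
\begin{proof}
Take a real $\chi\in C_c^\infty(\R^2)$ equal to $1$ near $0$. Put $\chi_{1,j}=-2Q_j\chi$ and $\chi_{2,j}=\chi$. For $i=1,2$ define
\[
\phi_{i,j}=(2\pi)^{-3}\iint e^{i(\omega t+\xi y+\eta\cdot x')}\hat\psi(\omega)\hat\chi_{i,j}(\eta)\,d\omega\,d\eta,\qquad \xi=\frac{\omega^2-1-|\eta|^2}{2\omega}.
\]
This is a free Klein--Gordon wave. Changing variables from $\omega$ to $\xi$ shows that its data are Schwartz functions. For $|y|\le1$, it and its $y$-derivative are uniformly Schwartz in $(t,x')$. On $y=0$ it equals $\psi(t)\chi_{i,j}(x')$. Set
\[
w_i^0=\ell^{-1/2}\sum_{j=1}^J\phi_{i,j}(t-t_j,x_1-t_j,x'),\qquad h^0=\Re\big(w_1^0\overline{w_2^0}\big).
\]
We recall that, for free waves with Schwartz data, every derivative decays in $L^p$ like $\jb t^{-3(1/2-1/p)}$, $2\le p\le\infty$. In particular, the energy inner products of two packets are $O(\jb{t_j-t_{j'}}^{-3/2})$. Thus, for every $N$,
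\[
\|w^0[0]\|_{\cH^N}+\|w^0\|_{L^2W^{N,\infty}}\ls\ep_w .
\]
For $t\in I_j$ and $|y|\le1$, all packets but the $j$th are $O(\ell^{-\infty})$. Expanding the $j$th at $y=0$ shows that $h'=h^0+2\ell^{-1}\vartheta'Q_j$ satisfies \eqref{h2} there. For $|y|\ge1$ the bound is immediate.

Let $w$ have the same data as $w^0$. For each $N\ge4$ and large $\ell$, Theorem \ref{thmG} gives a global solution with
\[
\|w\|_{L^\infty H^N}+\|(w,\partial w)\|_{L^2L^\infty}\ls\ep_w .
\]
It is smooth by persistence of regularity. We estimate $n_N=\|w-w^0\|_{L^2W^{N,7}}$.

The free propagator maps $W^{N+4,7/6}$ to $W^{N,7}$ with norm $O(\jb t^{-15/14})$, which is integrable. Apply Young's inequality to Duhamel's formula with source $h\partial_1^2w$. Terms containing $w-w^0$ are estimated with that factor in $L^7$ and the other two in $L^{14/5}$. This gives
\[
n_N\ls\|w^0\|^3_{L^6W^{N+6,7/2}}+\ep_w^2\,n_{N+6}.
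\]
For $t\in I_j$, the decay in $L^{7/2}$ gives
\[
\|w^0(t)\|_{W^{N+6,7/2}}\ls\ell^{-1/2}\big(\jb{t-t_j}^{-9/14}+J^{5/14}\ell^{-9/14}\big)\ls\ell^{-1/2}\big(\jb{t-t_j}^{-9/14}+\ell^{-2/7}\big).
\]
The sixth power of the last parenthesis has bounded integral over $I_j$. Hence
\[
n_N\ls\ell^{-3/2}J^{1/2}+\ep_w^2n_{N+6}.
\]
We also have $n_N\ls T^{1/2}$ for every $N$, and $\ep_w$ is a negative power of $\ell$. A fixed number of iterations therefore gives $n_N\ls\ep_w/\ell$. By Sobolev embedding, \eqref{h1} follows, and so does the bound for $h''=h-h^0$.
\end{proof}

\subsection{The guided pulse and its iterates}
Set
\[
A=\ell^{2\gamma-2},\qquad\Gamma=AT\sim\ell^\gamma,\qquad M_n=A\Gamma^n\mu^{-1/2}\rho .
\]
For a function $G(t,Y,X)$ write $[G](t,x)=G(t,\mu y,x'/\rho)$. Since $\mu\rho^2=\ell$, the chain rule gives
\begin{equation}\label{par}
\mathcal L_h[\mu^{-1}\partial_Y^{-1}G]=-2\big[\partial_tG-\ell^{-1}\mathcal GG\big]-\mu h[\partial_YG]+\mu^{-1}[\partial_Y^{-1}\partial_t^2G].
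\end{equation}

Define $\cU(t)$ for $t\in I_j$, $1\le j\le d$, by
\[
\cU(t)=E^{(t-t_j)/\ell}K_j^{\vartheta(t-t_j)}E\,K_{j-1}\cdots EK_1E^{1/2},
\]
and extend it with period $d\ell$. For $j=1$ the factors to the right of $K_1^\vartheta$ reduce to $E^{1/2}$. Then $\cU(0)=I$, and $\cU$ is continuous except at multiples of $d\ell$. There it jumps by $O(\rho^k)=O(\ell^{-1})$, by Lemma \ref{optics}(i). On $I_j$, with $\sigma=(t-t_j)/\ell$,
\begin{equation}\label{dU}
\partial_t\cU=\big(\ell^{-1}\mathcal G+\vartheta'(t-t_j)E^\sigma k_jE^{-\sigma}\big)\cU,\qquad E^\sigma k_jE^{-\sigma}=k_j+O(|\sigma|).
\end{equation}

Let $\cM(t)g=\cU^{-1}((\cU g_0)(\cU g))$. For $1\le n\le m$ define
\[
g_n(t)=-\frac1{2T}\int_0^t\cM(t')g_{n-1}(t')\,dt' .
\]
These functions are bounded in $\mathcal S_+$. The operators $\cM(t)$ are periodic and uniformly bounded on $L^2$. As $\ell\to\infty$, their mean over a period converges strongly to $\overline\cM$, and the number of periods tends to infinity. By induction on $n$,
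\begin{equation}\label{gn}
g_n(t)=\frac1{n!}\Big(-\frac t{2T}\Big)^n\overline\cM^ng_0+o(1)\quad\text{in }L^2,\text{ uniformly on }[0,T].
\end{equation}

The approximate iterates are
\[
\tilde z_n=A\Gamma^n[\mu^{-1}\partial_Y^{-1}\cU g_n],\qquad\text{so that}\qquad\partial_1\tilde z_n=A\Gamma^n[\cU g_n].
\]
Let $v$ solve $\mathcal L_hv=0$ with $v[0]=\tilde z_0[0]$. These are Schwartz data, and
\begin{equation}\label{small}
\|v[0]\|_{\cH^s}\ls\mu^{s-1}M_0\ls\ell^{-2\gamma+4\delta}\to0 .
\end{equation}
The exact iterates are $z_0=v$ and, for $n\ge1$, the solutions of
\[
\mathcal L_hz_n=\partial_1v\,\partial_1z_{n-1},\qquad z_n[0]=0 .
\]

\begin{lemma}\label{err}
We have $\sup_{0\le t<T}\|z_m[t]-\tilde z_m[t]\|_{\cH^1}=o(M_m)$ as $\ell\to\infty$.
\end{lemma}
\begin{proof}
\textbf{Step 1: residuals.} Let $r_n=\mathcal L_h\tilde z_n-\partial_1\tilde z_0\,\partial_1\tilde z_{n-1}$ on each $I_j$, the product being omitted when $n=0$. Use \eqref{par} and \eqref{dU}. The term with $g_n'$ cancels the product, and the term $\vartheta'k_j$ cancels the main part of $h$. The remaining terms have the following sizes in $L^1(I_j;L^2)$, relative to $M_n$.
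\begin{itemize}
\item The term with $\partial_t^2$ is $O(\mu^{-1})$, because $\partial_t^2(\cU g_n)=O(\ell^{-1}+\jb{t-t_j}^{-2})$.
\item The error $O(|\sigma|)$ in \eqref{dU} gives $O(\ell^{-1})$.
\item The term with $h'$ is $O(\ell^{-1}+\rho^{k+1}+\mu\ell^{-3})=O(\ell^{-1})$. This follows from \eqref{h2}, since $y=Y/\mu$ and $x'=\rho X$.
\end{itemize}
The term with $h''$ contributes $O(\mu\ep_w^2/\ell)$ over the whole interval $[0,T]$.

The jumps of $\tilde z_n[t]$ at the points $j\ell$ are $O(M_n/\ell)$ in $\cH^1$. So are the data $\tilde z_n[0]$ for $n\ge1$. The residuals and the jumps therefore have total size
\begin{equation}\label{res}
O(\rho^{-2}\ep_w^2M_n)=O(\ell^{2\delta-\gamma}M_n).
\end{equation}

\textbf{Step 2: an $L^\infty$ bound for $v$.} By \eqref{h1}, the energy estimate for $\mathcal L_h$ holds on $[0,T]$ with a uniform constant. Commuting with up to three derivatives $\mu^{-1}\nabla$ gives
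\[
\|\jb{D/\mu}^3(\partial_tv,\Lambda v)\|_{L^\infty L^2}\ls M_0,\qquad \|\jb{D/\mu}^2(h\partial_1^2v)\|_{L^1L^2}\ls\mu\ep_w^2M_0 .
\]
Here $M_0=A\mu^{-1/2}\rho$ and $\mu\ep_w^2=J\rho^{-2}\ge1$. Apply Lemma \ref{strich} and \eqref{K2} to the dyadic pieces of $(\partial_t\mp i\Lambda)v$, and sum. We obtain $\|\partial_1v\|_{L^2L^\infty}\ls\mu^{1+\delta}J^{1/2}\rho^{-1}M_0$. Hence
\begin{equation}\label{vinf}
\|\partial_1v\|_{L^1L^\infty}\ls(JT)^{1/2}\mu^{1/2+\delta}A=\Gamma\rho^{-1}\mu^\delta\le\Gamma\ell^{3\delta}.
\end{equation}

\textbf{Step 3: induction.} Let $e_n=M_n^{-1}\sup_t\|z_n[t]-\tilde z_n[t]\|_{\cH^1}$. By \eqref{res}, $e_0\ls\ell^{2\delta-\gamma}$. For $n\ge1$,
\[
\mathcal L_h(z_n-\tilde z_n)=\partial_1v\,\partial_1(z_{n-1}-\tilde z_{n-1})+\partial_1(v-\tilde z_0)\,\partial_1\tilde z_{n-1}-r_n .
\]
We use \eqref{res}, \eqref{vinf} and $\|\partial_1\tilde z_{n-1}\|_{L^1L^\infty}\ls\Gamma^n$. The energy estimate gives
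\[
e_n\ls\ell^{3\delta}e_{n-1}+e_0+\ell^{2\delta-\gamma}.
\]
Thus $e_m\ls\ell^{(3m+2)\delta-\gamma}\to0$.
\end{proof}

\subsection{Blow-up}
Let $0\le\phi\le1$ be a fixed bump function on $\R^{1+3}$, supported in the open unit ball and equal to $1$ near its center. Translate the center to $(t,x_1,x')=(T-1,T-1,0)$. The function $\partial_1\tilde z_m$ is concentrated at distance $o(1)$ from the ray $y=0$, $x'=0$. By \eqref{gn}, Lemma \ref{optics}(ii) and Lemma \ref{err},
\begin{equation}\label{big}
\iint|\partial_1z_m|^2\phi^4\,dx\,dt\gtrsim M_m^2,\qquad M_m\gtrsim\ell^{m\gamma-3}\to\infty .
\end{equation}

For $\theta\in\mathbb C$ with $|\theta|=1$, prescribe for the unknowns $(w,v,z,\zeta)$ of \eqref{ex} the data
\[
\big(w[0],\ \theta v[0],\ v[0],\ 0\big).
\]
By Lemma \ref{metric} and \eqref{small}, their $\cH^s$ norm tends to $0$ as $\ell\to\infty$. The components $w$, $\theta v$ and $z$ exist and are smooth on $[0,T]$, since the equations for the last two are linear. Moreover $z=\sum_{n\ge0}\theta^nz_n$, and this Volterra series converges in the energy norm on $[0,T]$. By Parseval's identity in $\theta$ and \eqref{big}, we can choose $\theta$ so that
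\begin{equation}\label{big2}
\iint|\partial_1z|^2\phi^4\,dx\,dt\gtrsim M_m^2 .
\end{equation}

Suppose that $\zeta$ exists on $[0,T]$. Multiply its equation by $\phi^4$ and integrate by parts. By \eqref{h1},
\[
\iint(\zeta^2+|\partial_1z|^2)\phi^4=\iint\zeta\big(\Box\phi^4+\phi^4-\partial_1^2(h\phi^4)\big)\le C\iint|\zeta|\phi^2\le\iint\zeta^2\phi^4+C',
\]
where $C'$ does not depend on $\ell$. This contradicts \eqref{big2} for large $\ell$. So $\zeta$ has a lifespan $T_*\le T$. It solves a semilinear equation with smooth coefficients, a smooth source and the nonlinearity $\zeta^2$. Such a solution continues as long as it stays bounded, so $\|\zeta(t)\|_{L^\infty}$ is unbounded as $t\to T_*$. \qed

\appendix
\section{\textbf{Auxiliary results}}\label{app}

The first lemma lists standard consequences of Bony's decomposition; see \cite[Chapter 2]{BCD}.

\begin{lemma}\label{std}
Let $s>1$, and let $P^\lambda$ be a bounded family of dyadic multipliers. Then
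\begin{gather*}
\|fg\|_{H^{s-1}}\ls\|f\|_\infty\|g\|_{H^{s-1}}+\|f\|_{H^{s-1}}\|g\|_\infty,\\
\big\|\lambda^{s-1}\|[P^\lambda,f]\nabla g\|\,\big\|_{\ell^2_\lambda}\ls\|f\|_{W^{1,\infty}}\|g\|_{H^{s-1}}+\|f\|_{H^s}\|g\|_\infty .
\end{gather*}
If $G$ is smooth and vanishes to order $j\ge1$ at the origin, and $\|u\|_\infty\le1$, then
\[
\|G(u)\|_{\mathcal X}\ls\|u\|_\infty^{j-1}\|u\|_{\mathcal X}\qquad\text{for }\mathcal X=H^{s-1},\ H^s,\ B^1_{\infty,1}.
\]
\end{lemma}

The second lemma was used in the proof of Lemma \ref{bil}.

\begin{lemma}\label{ulem}
Suppose that $\sup_\xi\|\partial_{\eta,\xi}^\alpha m(\cdot,\xi)\|_{L^2_\eta}\le M$ for $|\alpha|\le8$. Then $T_m(f)$ has norm $O(M\|f\|_\ul)$ on $L^2$ and on $L^2_\ul$.
\end{lemma}
\begin{proof}
The Cauchy--Schwarz inequality, first in $\eta$ and then in $\xi$, gives
\begin{equation}\label{cs}
|\jb{T_m(f)g,g'}|\ls\|m\|_{L^\infty_\xi L^2_\eta}\|f\|\,\|g\|\,\|g'\| .
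\end{equation}
Write $T_m(f)g(x)=\iint\check m(y,z)f(x-y)g(x-z)\,dy\,dz$. Decompose $\check m$ by a smooth translation-invariant partition of unity into pieces supported near the points $j=(j',j'')\in\mathbb Z^6$. Their symbols $m_j$ are convolutions of $m$ with modulations of a fixed Schwartz function. Integration by parts gives $\|m_j\|_{L^\infty_\xi L^2_\eta}\ls M\jb j^{-8}$.

On a unit cube $Q$, the function $T_{m_j}(f)g$ depends only on $f$ on $Q^*-j'$ and on $g$ on $Q^*-j''$, where $Q^*$ is a fixed enlargement of $Q$. So \eqref{cs} yields
\[
\|T_{m_j}(f)g\|_{L^2(Q)}\ls M\jb j^{-8}\|f\|_\ul\|g\|_{L^2(Q^*-j'')}.
\]
Take the $\ell^2$ norm or the supremum over $Q$, and then sum over $j$.
\end{proof}

\end{document}
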